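\documentclass{amsart}
\usepackage{amssymb}

\def\R{{\mathbb R}}
\def\M{{\mathcal M}}
\def\N{{\mathcal N}}
\def\T{{\mathcal T}}
\def\E{{\mathcal E}}
\def\mass{{\mathbf M}}
\def\ve{\varepsilon}
\def\wto{\rightharpoonup}
\def\supp{\operatorname{supp}}

\newtheorem{teo}{Theorem}[section]
\newtheorem{lema}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{corol}[teo]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[teo]{Remark}
\numberwithin{equation}{section}

\begin{document}
\parskip 3pt

\title[Concentration-compactness and circulation integrals]{The concentration-compactness principle for measures with differential constraints and applications to the Brezis--Van Schaftingen problem on circulation integrals.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{46E35, 35A23, 49Q20}
\keywords{Concentration-compactness principle; Bourgain--Brezis inequalities; optimal constants; divergence-free measures}

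\begin{abstract}
We prove a concentration-compactness principle, with loss of mass at infinity, for vector measures subject to a cocanceling differential constraint. As an application we show that the best constant in the Bourgain--Brezis--Mironescu inequality for circulation integrals is achieved in every dimension, and that each extremal divergence-free measure is carried by a single Jordan curve with H\"older continuous tangent. This answers the attainment question of Brezis and Van Schaftingen.
\end{abstract}

\maketitle

\section{Introduction.}

Over the last two decades it has become clear that many estimates which fail in $L^1$ are restored by a differential constraint. We refer to \cite{BB,LS} for div-curl and Hodge systems, \cite{Strauss} for the symmetric gradient, \cite{SSV} for Riesz potentials, \cite{VS} for the general theory and \cite{VS2} for a survey.

The prototype is the inequality of Bourgain, Brezis and Mironescu \cite{BBM}: if $\Gamma\subset\R^n$, $n\ge2$, is a closed rectifiable curve with unit tangent $\tau$ and length $|\Gamma|$, then
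\begin{equation}\label{circ}
\int_\Gamma\varphi\cdot\tau\le C\,|\Gamma|\,\|\nabla\varphi\|_{n}\qquad\text{for all }\varphi\in C_c^\infty(\R^n;\R^n).
\end{equation}
It remains true when the curve is replaced by a divergence-free measure \cite{BB}. Brezis and Van Schaftingen \cite{BVS} raised the problem of finding the optimal constant and of deciding whether it is achieved. For $n=2$ this reduces to the isoperimetric inequality. For $n\ge3$ we know of no existence result, either among curves or among measures.

There are two obstacles. The inequality is invariant under translations and dilations, so a maximizing sequence may concentrate or spread out. Moreover, longer and longer curves, divided by their lengths, may converge to a diffuse measure, such as an irrational flow on a torus.

The usual tool against the first obstacle is the concentration-compactness principle of Lions \cite{Lions}, completed at infinity by Chabrowski \cite{Chab}. Fern\'andez Bonder, Saintier and Silva \cite{FSS} obtained it for the Gagliardo seminorm in $\R^n$ when $sp<n$. Their idea is that the nonlocal error produced by a cut-off function has no compact support, but decays fast enough to be compact in a weighted Lebesgue space. We use this idea at the endpoint $sp=n$, both for the test fields and for the measures. We then remove the second obstacle by a closing argument for the flow lines of an extremal measure.

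\medskip

Let us fix the notation. Let $n\ge 2$, $0<s\le1$, $p=n/s$, $q=p/(p-1)$, and let $V$ be a Euclidean space. For $\varphi\colon\R^n\to V$ we set, following \cite{FSS},
$$
|D^s\varphi(x)|^p=\int_{\R^n}\frac{|\varphi(x)-\varphi(y)|^p}{|x-y|^{2n}}\,dy\qquad\text{if }s<1,
$$
and we let $|D^1\varphi|$ be the Euclidean norm of $\nabla\varphi$. In both cases $[\varphi]_s=\|\,|D^s\varphi|\,\|_p$.

Let $L(D)$ be a homogeneous linear differential operator with real constant coefficients, acting on $V$-valued maps. We always assume that it has constant rank and is cocanceling:
\begin{align}
&\tag{$L_1$}\label{L1}\dim\ker L(\xi)\text{ is positive and independent of }\xi\neq0,\\
&\tag{$L_2$}\label{L2}\textstyle\bigcap_{\xi\ne0}\ker L(\xi)=\{0\}.
\end{align}
The divergence and the curl are examples. We denote by $\M$ the space of finite $V$-valued measures $\mu$ with $L(D)\mu=0$, by $\mass(\mu)=|\mu|(\R^n)$ the mass, and by $\wto$ the weak convergence against $C_0(\R^n)$. Van Schaftingen \cite[Theorem 1.4 and Section 8]{VS} proved that, for $0<s\le 1$,
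\begin{equation}\label{VS}
\|\mu\|_{-s}:=\sup\Big\{\int\varphi\cdot d\mu\colon\varphi\in C_c^\infty,\ [\varphi]_s\le1\Big\}\le C\,\mass(\mu)\qquad\text{for }\mu\in\M.
\end{equation}
He states this for integrable functions, and it extends to measures by mollification.

A \emph{rescaling} is the push-forward by a map $x\mapsto(x-a)/r$, $r>0$. Rescalings preserve $\M$ and both sides of \eqref{VS}. We call a nonzero seminorm $\N$ on $\M$ \emph{admissible} if it is invariant under rescalings and $\N\le C\|\cdot\|_{-s}$ for some $s\in(0,1)$. Its best constant is
\begin{equation}\label{A}
A=\sup_{\mu\in\M\setminus\{0\}}\frac{\N(\mu)}{\mass(\mu)}\in(0,\infty).
\end{equation}
By the Sobolev embeddings \cite[2.7.1]{Triebel}, all the norms $\|\cdot\|_{-s}$, $0<s\le1$, are admissible. So is $\|G\mu\|_{n/(n-\alpha)}$, unless it vanishes identically, whenever $G$ is a Fourier multiplier whose symbol is smooth off the origin and homogeneous of degree $-\alpha\in(-n,0)$.

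Our compactness theorem is the following.

\begin{teo}\label{CCP}
Let $\N$ be admissible. Let $\{\mu_k\}\subset\M$ be such that $\mass(\mu_k)$ converges, $\mu_k\wto\mu$ and $|\mu_k|\wto m$. Let $x_i$, $i\in I$, be the atoms of $m$, and set
$$
m_i=m(\{x_i\}),\qquad m_\infty=\lim_{R\to\infty}\limsup_{k\to\infty}|\mu_k|(\{|x|>R\}).
$$
Then $\mu\in\M$ and
\begin{align}
& m\ge|\mu|+\sum_{i\in I}m_i\delta_{x_i},\label{ccp1}\\
& \lim_{k\to\infty}\mass(\mu_k)=m(\R^n)+m_\infty,\label{ccp2}\\
& \limsup_{k\to\infty}\N(\mu_k-\mu)\le A\Big(\sum_{i\in I}m_i+m_\infty\Big).\label{ccp3}
\end{align}
\end{teo}

The content of the theorem is \eqref{ccp3}. The difficulty is that multiplication by a cut-off function destroys the constraint. We restore it by a nonlocal correction, which turns out to be compact in the dual of the weighted space suggested by \cite{FSS}.

\medskip

As an application we prove that \eqref{A} is achieved for every admissible seminorm. Our main result concerns \eqref{circ} and its fractional versions: \emph{the optimal constant is achieved by a Jordan curve with H\"older continuous tangent, and every extremal divergence-free measure is a multiple of such a curve.} We do not compute the constant, and we do not decide whether the optimal curves are circles.

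The closest earlier results that we know are these. The loss of compactness in $BV$ is described in \cite{Lions,AT}. Atomic defects for bilinear pairings appear in \cite{Lions} for Jacobians and in \cite{BCM} for div-curl products. Extremals for Sobolev inequalities involving the curl were found in \cite{FL,MS}, for exponents larger than one; see also \cite{BG} for higher order affine inequalities. The optimal constant in \eqref{circ} is not treated in these works.

The precise statements of the applications are given in Section 3.

\section{Concentration-compactness principle}

Let $W(x)=(1+|x|)^{-2n}$, and let $\T$ be the class of smooth functions that are constant outside a compact set. A \emph{cut-off} is a function in $\T$ with values in $[0,1]$.

We begin with the decay estimate and the product estimate of \cite{FSS}, which remain valid for $sp=n$.

\begin{lema}\label{decay}
Let $\theta$ be Lipschitz with $|\theta|+r|\nabla\theta|\le\Lambda$. Then $|D^s\theta|^p\le Cr^{-n}$, with $C=C(n,s,\Lambda)$. If moreover $\theta$ is scalar and constant outside $B_{2r}(x_0)$, then
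\begin{equation}\label{dec}
|D^s\theta(x)|^p\le C\,r^n(r+|x-x_0|)^{-2n},
\end{equation}
and, for every measurable set $U$,
\begin{equation}\label{prod}
\big\||D^s(\theta\varphi)|\big\|_{L^p(U)}\le\big\|\theta|D^s\varphi|\big\|_{L^p(U)}+\big\|\varphi|D^s\theta|\big\|_{L^p(\R^n)}.
\end{equation}
\end{lema}

\begin{proof}
Only $s<1$ needs an argument. Since $p>n$,
$$
|D^s\theta|^p\le C\int\min\{1,|h|/r\}^p|h|^{-2n}\,dh=Cr^{-n}.
$$
If $|x-x_0|>4r$, only the points $y\in B_{2r}(x_0)$ contribute to $|D^s\theta(x)|$, and \eqref{dec} follows. For \eqref{prod}, apply Minkowski's inequality and Fubini's theorem to
$$
\theta(x)\varphi(x)-\theta(y)\varphi(y)=\theta(x)(\varphi(x)-\varphi(y))+\varphi(y)(\theta(x)-\theta(y)).
$$
\end{proof}

Let $X$ be the completion of the $V$-valued functions in $\T$ for the norm $[\varphi]_s+\|\varphi\|_{L^p(W)}$. It is a reflexive space of functions. By Lemma \ref{decay}, multiplication by a cut-off is bounded on $X$. The next lemma takes the place of the weighted embedding of \cite{FSS}.

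\begin{lema}\label{weight}
Let $\varphi_k\in X$ satisfy $[\varphi_k]_s\le1$ and $\int_{B_1}\varphi_k=0$. Then $\|\varphi_k\|_X\le C(n,s)$, and a subsequence converges weakly in $X$, strongly in $L^p(W)$ and a.e.
\end{lema}

\begin{proof}
Write $\varphi_B$ for the mean of $\varphi$ on $B$. As $sp=n$, Poincar\'e's inequality on a ball $B$ reads
\begin{equation}\label{poinc}
\frac1{|B|}\int_B|\varphi-\varphi_B|^p\le C\int_B|D^s\varphi|^p.
\end{equation}
Comparing the means on consecutive dyadic balls gives $\int_{B_{2^j}}|\varphi_k|^p\le C(1+j)^p2^{jn}$ for $j\ge0$. Hence
$$
\int_{|x|>2^J}|\varphi_k|^pW\le C\sum_{j\ge J}(1+j)^p2^{-jn},
$$
and we conclude by the Rellich--Kondrashov theorem.
\end{proof}

We record some properties of $\M$. It is closed under weak convergence. If $\mu\in\M$, then $L(\xi)\hat\mu(t\xi)=0$ for all $t>0$, so \eqref{L2} gives $\mu(\R^n)=0$. Blowing up $\mu$ at a point $a$ we find $\mu(\{a\})\delta_0\in\M$, and therefore $\mu$ has no atoms. Since $\mu(\R^n)=0$, the integral $\int\varphi\cdot d\mu$ extends from $\T$ to a pairing on $X$, with
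$$
|\langle\mu,\varphi\rangle|\le\|\mu\|_{-s}[\varphi]_s.
$$
Weakly convergent sequences have bounded mass. So, by density and \eqref{VS},
\begin{equation}\label{weak}
\nu_k\in\M,\ \nu_k\wto0\quad\Longrightarrow\quad\langle\nu_k,\varphi\rangle\to0\ \text{ for all }\varphi\in X.
\end{equation}

In the rest of this section $s<1$. Let $Y=L^q(W^{1-q})$, which is the dual of $L^p(W)$ for the unweighted integral. Since $W$ is integrable, $Y\subset L^1$. We now show how to cut a measure without leaving $\M$.

\begin{lema}\label{cut}
For scalar $\eta\in\T$ there are linear maps $R_\eta\colon\M\to Y$, depending linearly on $\eta$ and with $R_1=0$, such that
$$
\nu^\eta:=\eta\nu+(R_\eta\nu)\,dx\in\M\qquad\text{for all }\nu\in\M.
$$
If $\nu_k\in\M$ and $\nu_k\wto0$, then $R_\eta\nu_k\to0$ in $Y$.
\end{lema}

\begin{proof}
After subtracting a constant we may assume that $\eta\in C_c^\infty$. Let $Q$ be the Fourier multiplier whose symbol is the orthogonal projection onto $(\ker L(\xi))^\perp$. By \eqref{L1} this symbol is smooth off the origin. Thus $Q$ is the sum of a constant matrix and a principal value convolution with a kernel $K$, which is smooth off the origin and homogeneous of degree $-n$. We have $L(D)(\lambda-Q\lambda)=0$ for every finite measure $\lambda$, and $Q\nu=0$ for $\nu\in\M$. In particular,
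$$
Q(\eta\nu)=Q(\eta\nu)-\eta Q\nu=\int K(\cdot-y)\big(\eta(y)-\eta(\cdot)\big)\,d\nu(y).
$$

Fix $\rho\in C_c^\infty$ with $\int\rho=1$, independently of $\eta$. Put $\lambda=\eta\nu-\rho\int\eta\,d\nu$ and $\nu^\eta=\lambda-Q\lambda$. Then $R_\eta\nu(x)=\int H(x,y)\,d\nu(y)$, where
$$
H(x,y)=K(x-y)\big(\eta(x)-\eta(y)\big)+\eta(y)H_0(x),\qquad H_0v=Q(\rho v)-\rho v\quad(v\in V).
$$
The function $H_0$ is smooth, and $H_0(x)=K(x)+O(|x|^{-n-1})$ at infinity. If $B_R$ contains the supports of $\eta$ and $\rho$, we obtain
$$
|H(x,y)|\le C|x-y|^{1-n}\ \text{ for }|x|\le2R,\qquad |H(x,y)|\le C|\eta(y)|\,|x|^{-n-1}\ \text{ for }|x|>2R.
$$
Since $q=n/(n-s)$, each of the inequalities $(n-1)q<n$ and $(n+1)q-2n(q-1)>n$ is equivalent to $s<1$. By Vitali's theorem, the map $y\mapsto H(\cdot,y)$ is then continuous with values in $Y$, and it vanishes at infinity. It is therefore a uniform limit of finite sums $\sum_jf_j(y)H_j$, with $f_j\in C_c(\R^n)$ and $H_j$ matrices with entries in $Y$. Both assertions follow.
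\end{proof}

The pieces obtained in this way are asymptotically decoupled.

\begin{lema}\label{decouple}
Let $\nu_k\in\M$, $\nu_k\wto0$. Let $\eta_j,\zeta_j$ be finitely many cut-offs with $\zeta_j=1$ on $\supp\eta_j$ and $\sum_j\zeta_j\le\Theta$. Then
$$
\limsup_{k\to\infty}\Big\|\sum_j\nu_k^{\eta_j}\Big\|_{-s}\le\Theta^{\frac1p}\Big(\sum_j\limsup_{k\to\infty}\|\nu_k^{\eta_j}\|_{-s}^q\Big)^{\frac1q}.
$$
\end{lema}

\begin{proof}
Pass to a subsequence realizing the left-hand side. Choose $\varphi_k$ as in Lemma \ref{weight} such that $\sum_j\langle\nu_k^{\eta_j},\varphi_k\rangle$ has the same limit. We may assume that $\psi_k=\varphi_k-\varphi\to0$ in $L^p(W)$ and a.e., for some $\varphi\in X$. The Brezis--Lieb lemma \cite{BL}, applied to the difference quotients on $\R^{2n}$, gives $\limsup[\psi_k]_s\le1$.

By \eqref{weak}, $\langle\nu_k^{\eta_j},\varphi\rangle\to0$. Since $(1-\zeta_j)\eta_j=0$, we also have, by density and Lemma \ref{cut},
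$$
\langle\nu_k^{\eta_j},(1-\zeta_j)\psi_k\rangle=\int(1-\zeta_j)\psi_k\cdot R_{\eta_j}\nu_k\,dx\to0.
$$
Finally, $|D^s\zeta_j|^p\le CW$ by \eqref{dec}. Hence \eqref{prod} yields
$$
\langle\nu_k^{\eta_j},\varphi_k\rangle=\langle\nu_k^{\eta_j},\zeta_j\psi_k\rangle+o(1)\le\|\nu_k^{\eta_j}\|_{-s}\Big(\int\zeta_j^p|D^s\psi_k|^p\Big)^{\frac1p}+o(1).
$$
Sum over $j$ and use H\"older's inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{CCP}]
Lower semicontinuity gives $m\ge|\mu|$. Since $|\mu|$ has no atoms, \eqref{ccp1} follows. For $\eta\in\T$ we have
$$
\int\eta\,d|\mu_k|\to\int\eta\,dm+\eta(\infty)\big(\lim_k\mass(\mu_k)-m(\R^n)\big).
$$
Taking cut-offs that vanish on $B_R$ and equal $1$ outside $B_{2R}$, and letting $R\to\infty$, we get \eqref{ccp2}.

To prove \eqref{ccp3}, fix $s<1$ with $\N\le C\|\cdot\|_{-s}$ and put $\nu_k=\mu_k-\mu$. On $\R^n\cup\{\infty\}$ consider $\hat m=m+|\mu|+m_\infty\delta_\infty$, and write $x_\infty=\infty$. By Lemma \ref{cut},
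\begin{equation}\label{piece}
\limsup_{k\to\infty}\mass(\nu_k^\eta)\le\int\eta\,d\hat m\qquad\text{for every cut-off }\eta.
\end{equation}
Given $\ve>0$, let $F$ be the finite set $\{i\in I\colon m_i\ge\ve\}\cup\{\infty\}$. Choose cut-offs $\eta_i$, $i\in F$, with disjoint supports, such that $\eta_i=1$ near $x_i$ and
\begin{equation}\label{atoms}
\sum_{i\in F}\Big(\int\eta_i\,d\hat m-m_i\Big)\le\ve.
\end{equation}
The function $\eta_*=1-\sum_{i\in F}\eta_i$ has compact support, and each point of its support has a neighborhood of $\hat m$-measure less than $\ve$. Using a partition of unity adapted to a fine cubic lattice, write $\eta_*=\sum_j\theta_j$ with $\int\theta_j\,d\hat m\le\ve$. Lemma \ref{decouple} applies to the $\theta_j$ with $\Theta$ depending only on $n$. Together with \eqref{VS} and \eqref{piece} it gives
\begin{equation}\label{diffuse}
\limsup_{k\to\infty}\|\nu_k^{\eta_*}\|_{-s}\le C\Big(\sum_j\Big(\int\theta_j\,d\hat m\Big)^q\Big)^{\frac1q}\le C\ve^{\frac1p}\,\hat m(\R^n)^{\frac1q}.
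\end{equation}
Since $\nu_k=\sum_{i\in F}\nu_k^{\eta_i}+\nu_k^{\eta_*}$, we arrive at
$$
\limsup_{k\to\infty}\N(\nu_k)\le A\Big(\sum_{i\in F}m_i+\ve\Big)+C\ve^{\frac1p}.
$$
Letting $\ve\to0$ proves \eqref{ccp3}.
\end{proof}

The same decomposition shows that rescalings account for all the loss of compactness. We call a sequence $\{\nu_k\}\subset\M$ \emph{evanescent} if $g_k\nu_k\wto0$ for every sequence of rescalings $g_k$.

\begin{corol}\label{vanish}
If $\{\nu_k\}$ is evanescent, then $\|\nu_k\|_{-s}\to0$ for every $s\in(0,1)$.
\end{corol}

\begin{proof}
We first check that $\{\nu_k^\eta\}$ is evanescent for each cut-off $\eta$. By Lemma \ref{cut} it suffices to show that $\int\eta(x)f(\frac{x-a_k}{r_k})\cdot d\nu_k\to0$ when $\eta,f\in C_c^\infty$. For the indices with $r_k\ge1$, the integrands lie in a compact subset of $C_0(\R^n)$, and $\nu_k\wto0$. For the other indices the same argument applies after rescaling.

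Let $b<\infty$ be the least constant such that $\limsup\|\nu_k\|_{-s}\le b\limsup\mass(\nu_k)$ for all evanescent sequences. We claim that the constant $2^{-1/p}b$ also works, so that $b=0$. It is enough to consider sequences with $\mass(\nu_k)=1$ along which $\|\nu_k\|_{-s}$ converges.

Fix a compactly supported cut-off $\phi$ with $\phi(0)=1$. The function
$$
r\mapsto\max_{a\in\R^n}\int\phi\Big(\frac{x-a}{r}\Big)\,d|\nu_k|
$$
is continuous and tends to $1$ as $r\to\infty$. It tends to $0$ as $r\to0$, because $|\nu_k|$ has no atoms. After a rescaling we may thus assume that
$$
\int\phi\,d|\nu_k|=\max_a\int\phi(x-a)\,d|\nu_k|=\tfrac12.
$$
Along a subsequence $|\nu_k|\wto m$, with $m_i\le\frac12$ for all $i\in I$ and $m_\infty\le\frac12$. Decompose $\nu_k$ as in the previous proof, and apply Lemma \ref{decouple} with $\Theta=1$ to the cut-offs $\eta_i$, $i\in F$. By the definition of $b$ and \eqref{piece}--\eqref{diffuse},
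$$
\lim_{k\to\infty}\|\nu_k\|_{-s}\le b\Big(\sum_{i\in F}\Big(\int\eta_i\,d\hat m\Big)^q\Big)^{\frac1q}+C\ve^{\frac1p}\le b\,(\tfrac12+\ve)^{\frac1p}(1+\ve)^{\frac1q}+C\ve^{\frac1p}.
$$
The claim follows as $\ve\to0$.
\end{proof}

\section{Applications to optimal constants in limiting inequalities.}

We call $\mu\in\M\setminus\{0\}$ \emph{extremal} if $\N(\mu)=A\,\mass(\mu)$. Our first application is a general existence theorem.

\begin{teo}\label{exist}
Assume \eqref{L1} and \eqref{L2}, and let $\N$ be admissible. Let $\mu_k\in\M$ satisfy $\mass(\mu_k)=1$ and $\N(\mu_k)\to A$. Then, after rescalings and along a subsequence, $\mu_k$ converges weakly to an extremal measure $\mu$.

If $\N$ is a uniformly convex norm, then also $\N(\mu_k-\mu)\to0$ and $\mass(\mu)=1$.
\end{teo}

The norms $\|\cdot\|_{-s}$ are uniformly convex, being dual to subspaces of $L^p$.

For the second application we take $V=\R^n$ and $L(D)=\operatorname{div}$. An \emph{arc} is a curve of finite positive length parametrized by arc length, and a \emph{loop} is a closed arc. An arc $\sigma$ defines a measure $\mu_\sigma$ by $\int f\cdot d\mu_\sigma=\int_\sigma f:=\int f(\sigma)\cdot\sigma'\,dt$. If $\sigma$ is a loop, then $\mu_\sigma\in\M$ and $\mass(\mu_\sigma)\le|\sigma|$.

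\begin{teo}\label{curves}
Let $s=1$ and $n\ge3$, or $0<s<1$ and $n\ge2$. Let $L(D)=\operatorname{div}$ and $\N=\|\cdot\|_{-s}$. Then extremal measures exist, and each of them is a positive multiple of $\mu_\Gamma$ for some Jordan curve $\Gamma$ with H\"older continuous tangent.

In particular, $A$ is also the best constant in the inequality $\int_\Gamma\varphi\le C|\Gamma|[\varphi]_s$ for closed curves, and equality holds for such a Jordan curve and a nonconstant, locally H\"older continuous field $\varphi\in X$.
\end{teo}

\begin{remark}
The assumption on $s$ and $n$ says that $p>2$. The only case left out is $s=1$, $n=2$, which is the isoperimetric case treated in \cite{BVS}.
\end{remark}

The third application concerns the Riesz fractional gradient $\nabla^\alpha u=\nabla I_{1-\alpha}u$, where $I_{1-\alpha}$ is the Riesz potential, and the inequality of Schikorra, Spector and Van Schaftingen \cite{SSV}.

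\begin{corol}\label{riesz}
Let $n\ge2$ and $0<\alpha<1$. Among the functions $u\in L^{n/(n-\alpha)}(\R^n)$ for which $\nabla^\alpha u$ is a finite measure, the best constant in
$$
\|u\|_{n/(n-\alpha)}\le C\,\mass(\nabla^\alpha u)
$$
is achieved. Every extremal is a multiple of $(-\Delta)^{\frac{1-\alpha}2}\chi_E$, for a set $E$ of finite measure and finite perimeter.
\end{corol}

Theorem \ref{exist} follows quickly from Section 2. For Theorem \ref{curves} we decompose an extremal measure into flow lines by a theorem of Smirnov \cite{Smirnov}. Convexity alone does not force these lines to close up. We first show that they are regular and that nearby lines are roughly parallel, by the corner-cutting argument behind Mather's graph theorem \cite{Mather}. We then show that an almost optimal loop confines most of the measure to a very thin tube, inside which a flow line must return close to itself. This produces a better loop of nearly the same length, and we iterate. The step is similar in spirit to the closing arguments of ergodic optimization \cite{Contreras}.

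\subsection{Existence of extremal measures. Proof of Theorem \ref{exist}}

By Corollary \ref{vanish} the sequence is not evanescent. After rescalings and along a subsequence, $\mu_k\wto\mu\ne0$ and $|\mu_k|\wto m$. Put $\nu_k=\mu_k-\mu$. Theorem \ref{CCP} gives
\begin{equation}\label{chain}
A\le\N(\mu)+\limsup_{k\to\infty}\N(\nu_k)\le A\,\mass(\mu)+A\Big(\sum_{i\in I}m_i+m_\infty\Big)\le A.
\end{equation}
Hence equality holds throughout, and $\mu$ is extremal.

Let $\N$ be uniformly convex, and suppose that $t=\limsup\N(\nu_k)>0$. By \eqref{chain}, $\N(\mu+\nu_k)\to\N(\mu)+t$. So $\nu_k/t\to\mu/\N(\mu)$ in the norm $\N$, along a subsequence. Take a linear functional $\Lambda$ on $\M$ with $\Lambda(\mu)=\N(\mu)$ and $|\Lambda|\le\N\le C\|\cdot\|_{-s}$. By Lemma \ref{weight}, $\|\cdot\|_{-s}$ is equivalent on $\M$ to the norm of $X^*$. As $X$ is reflexive, $\Lambda=\langle\cdot,\varphi\rangle$ for some $\varphi\in X$. Then $\Lambda(\nu_k)\to0$ by \eqref{weak}, a contradiction. Therefore $t=0$, $\N(\mu)=A$ and $\mass(\mu)=1$.\qed

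\subsection{Calibrated arcs}

In this subsection and the next we work under the assumptions of Theorem \ref{curves}. Fix an extremal measure $\mu=\tau|\mu|$ with $\mass(\mu)=1$. By Lemma \ref{weight} there is $\varphi\in X$ with
$$
[\varphi]_s=1,\qquad\langle\mu,\varphi\rangle=A.
$$
Constants may depend on $\mu$ and $\varphi$, but not on the arcs under consideration. The \emph{excess} of a loop $\sigma$ is
$$
\E(\sigma)=|\sigma|-A^{-1}\langle\mu_\sigma,\varphi\rangle\ge0.
$$
Loops of small excess are close to $\mu$.

\begin{lema}\label{stab}
For every loop $\sigma$,
$$
\Big\|\mu-\frac{\mu_\sigma}{|\sigma|}\Big\|_{-s}\le2A\Big((p-1)\frac{\E(\sigma)}{|\sigma|}\Big)^{\frac12}.
$$
\end{lema}

\begin{proof}
For $p\ge2$ one has $\|f+g\|_p^2+\|f-g\|_p^2\le2\|f\|_p^2+2(p-1)\|g\|_p^2$, see \cite{BCL}. This holds for vector-valued functions too, because Euclidean spaces embed isometrically in $L^p$. Hence $[\varphi+\zeta]_s+[\varphi-\zeta]_s\le2+(p-1)[\zeta]_s^2$ for $\zeta\in X$. The measure $\nu=\mu_\sigma/|\sigma|$ satisfies $\|\nu\|_{-s}\le A$, so
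$$
2A-A\frac{\E(\sigma)}{|\sigma|}+\langle\mu-\nu,\zeta\rangle=\langle\mu,\varphi+\zeta\rangle+\langle\nu,\varphi-\zeta\rangle\le2A+A(p-1)[\zeta]_s^2.
$$
Thus $t\|\mu-\nu\|_{-s}\le A\E(\sigma)/|\sigma|+A(p-1)t^2$ for all $t>0$, and we optimize in $t$.
\end{proof}

We next construct a calibration. The functional $A^{-1}\langle\cdot,\varphi\rangle$ has norm at most one on $\M\cap L^1$. By the Hahn--Banach theorem it is represented by a field $Z\in L^\infty$ with $|Z|\le1$. Let $Z_j=Z*\rho_j$, where the $\rho_j$ are even mollifiers. Then $|Z_j|\le1$ and, by \eqref{weak},
\begin{equation}\label{Z}
\int Z_j\cdot d\nu=A^{-1}\langle\rho_j*\nu,\varphi\rangle\to A^{-1}\langle\nu,\varphi\rangle\qquad\text{for all }\nu\in\M.
\end{equation}
Passing to a subsequence, we assume that $\sum_j(1-\int Z_j\cdot d\mu)<\infty$.

We call an arc $\gamma$ \emph{calibrated} if $\int_\gamma Z_j\to|\gamma|$. Subarcs and concatenations of calibrated arcs are calibrated. By \eqref{Z}, a loop is calibrated exactly when its excess vanishes. For an arc $\sigma$, let $c(\sigma)$ be the distance between its endpoints, and let $\bar\sigma$ be the loop obtained by closing it with a segment. Then \eqref{Z} gives
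\begin{align}
&\limsup_{j\to\infty}\int_\sigma Z_j\le c(\sigma)+A^{-1}\langle\mu_{\bar\sigma},\varphi\rangle&&\text{for every arc }\sigma,\label{chord}\\
&\E(\bar\gamma)\le2c(\gamma)&&\text{for every calibrated arc }\gamma.\label{close}
\end{align}

We use Smirnov's theorem \cite[Theorem A]{Smirnov} in the following form. If $\mu$ is divergence-free of mass one and $T>0$, there is a probability measure $P_T$ on arcs $\gamma\colon[0,T]\to\R^n$ such that $\gamma(0)$ and $\gamma(T)$ both have law $|\mu|$, and
\begin{equation}\label{smirnov}
T\mu=\int\mu_\gamma\,dP_T,\qquad T|\mu|(B)=\int|\{t\colon\gamma(t)\in B\}|\,dP_T
\end{equation}
for all Borel sets $B$. For our measure, \eqref{smirnov} shows that $\sum_j(T-\int_\gamma Z_j)$ is $P_T$-integrable. Hence \emph{$P_T$-almost every arc is calibrated}. Testing \eqref{smirnov} with $\tau$ shows also that $\gamma'(t)=\tau(\gamma(t))$ for almost every $(\gamma,t)$.

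\begin{lema}\label{rough}
There is $r_0\in(0,1]$ such that
\begin{equation}\label{chordarc}
|\gamma|\le2c(\gamma)\qquad\text{for every calibrated arc with }|\gamma|\le r_0.
\end{equation}
Moreover, $|\mu|(B_r(x))\le Cr$ for every ball, and $\mu$ is supported in a closed ball $\mathcal B$.
\end{lema}

\begin{proof}
Choose $R$ and $\varphi_0\in C_c^\infty(B_R)$ with $[\varphi-\varphi_0]_s\le\frac16$. For a loop $\sigma$ we have $|\int_\sigma\varphi_0|\le\|\nabla\varphi_0\|_\infty|\sigma|^2$. So, for $r_0$ small,
\begin{equation}\label{third}
A^{-1}\langle\mu_\sigma,\varphi\rangle\le\tfrac13|\sigma|\qquad\text{if }|\sigma|\le2r_0\text{ or if }\sigma\text{ avoids }B_R.
\end{equation}
If $\gamma$ is calibrated and $|\gamma|\le r_0$, then \eqref{chord} gives $|\gamma|\le c(\gamma)+\frac13(|\gamma|+c(\gamma))$, which is \eqref{chordarc}. Such an arc spends a time at most $4r$ in a ball of radius $r$. By \eqref{smirnov} with $T=r_0$, we get $|\mu|(B_r(x))\le4r/r_0$.

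Suppose now that $\gamma$ is calibrated and avoids $B_R$. It can be closed outside $B_R$ by a path of length at most $c(\gamma)+\pi R$. From \eqref{Z} and \eqref{third} we obtain, as before,
$$
|\gamma|\le2c(\gamma)+2\pi R.
$$
Given any calibrated $\gamma\colon[0,T]\to\R^n$, apply this to the components of $\{t\colon|\gamma(t)|>R\}$. Those with both ends on $\partial B_R$ have length less than $11R$, so they stay in $\mathcal B=\overline{B_{7R}}$. The others contain $0$ or $T$, and their total length is at most $2|\gamma(0)|+2|\gamma(T)|+CR$. Therefore
$$
|\mu|(\R^n\setminus\mathcal B)\le2\int\min\Big\{1,\frac{2|x|}T\Big\}\,d|\mu|+\frac{CR}T,
$$
and the right-hand side tends to $0$ as $T\to\infty$.
\end{proof}

By \eqref{smirnov}, $P_T$-almost every arc lies in $\mathcal B$. We now improve \eqref{third} by Widman's hole-filling method \cite{Widman}. For $s<1$ the nonlocal tails are absorbed by the decay estimate \eqref{dec}.

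\begin{lema}\label{morrey}
There is $\beta\in(0,1)$ such that $\varphi\in C^{0,\beta}_{loc}$ and $|\langle\mu_\sigma,\varphi\rangle|\le C|\sigma|^{1+\beta}$ for every loop $\sigma$.
\end{lema}

\begin{proof}
Fix $x_0$ and $0<r\le1$, and write $B_r=B_r(x_0)$ and $e(r)=\int_{B_r}|D^s\varphi|^p$.

Let first $\zeta\in C_c^\infty(B_{2r})$ and $x\in B_{2r}$. The function $\zeta$ vanishes on more than half of $B_{8r}(x)$. Applying \eqref{poinc} to the balls $B_{2^{3-j}r}(x)$, we find
$$
|\zeta(x)|\le C\sum_{j\ge0}\Big(\int_{B_{2^{3-j}r}(x)}|D^s\zeta|^p\Big)^{\frac1p}.
$$
H\"older's inequality, Fubini's theorem and Lemma \ref{rough} then give
\begin{equation}\label{trace}
|\langle\mu,\zeta\rangle|\le C\sum_{j\ge0}r^{\frac1q}(2^{-j}r)^{\frac1p}[\zeta]_s\le Cr[\zeta]_s.
\end{equation}

Let $U=B_{2r}\setminus B_r$, and let $\eta\in C_c^\infty(B_{2r})$ be a cut-off with $\eta=1$ on $B_r$ and $|\nabla\eta|\le2/r$. We claim that
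\begin{equation}\label{annulus}
\int_{\R^n}|\varphi-\varphi_U|^p|D^s\eta|^p\le C\big(e(2r)-e(r)\big).
\end{equation}
For $s=1$ this is Poincar\'e's inequality on $U$. For $s<1$, by \eqref{dec} and Jensen's inequality, the left-hand side is at most
$$
C\int_U\int_{\R^n}\frac{|\varphi(y)-\varphi(x)|^p}{(r+|y-x_0|)^{2n}}\,dy\,dx.
$$
Since $|x-y|\le2(r+|y-x_0|)$ for $x\in U$, \eqref{annulus} follows.

Put $\zeta=\eta(\varphi-\varphi_U)$ and $\tilde\varphi=\varphi-\zeta=\varphi_U+(1-\eta)(\varphi-\varphi_U)$. By \eqref{prod} and \eqref{annulus},
$$
[\zeta]_s^p\le Ce(2r),\qquad\int_{B_{2r}}|D^s\tilde\varphi|^p\le C\big(e(2r)-e(r)\big).
$$
By density, \eqref{trace} applies to this $\zeta$. Hence $[\tilde\varphi]_s\ge A^{-1}\langle\mu,\tilde\varphi\rangle\ge1-Cr$. As $\tilde\varphi=\varphi$ outside $B_{2r}$, we deduce that
$$
1-Cr\le[\tilde\varphi]_s^p\le1-e(2r)+2\int_{B_{2r}}|D^s\tilde\varphi|^p\le1-e(2r)+C\big(e(2r)-e(r)\big).
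$$
Thus $e(r)\le\vartheta\,e(2r)+Cr$ for some $\vartheta\in(0,1)$. Iterating, and using $e\le1$, we get $e(r)\le Cr^{\beta p}$ for some $\beta\in(0,1)$, uniformly in $x_0$. By \eqref{poinc} and Campanato's criterion, $\varphi\in C^{0,\beta}_{loc}$.

If $\sigma$ is a loop through $x_0$ of length $r\le1$, then
$$
|\langle\mu_\sigma,\varphi\rangle|=|\langle\mu_\sigma,\zeta\rangle|\le Ar[\zeta]_s\le Cr^{1+\beta}.
$$
For longer loops the estimate follows from $|\langle\mu_\sigma,\varphi\rangle|\le A|\sigma|$.
\end{proof}

\begin{lema}\label{graph}
Every calibrated arc $\gamma$ satisfies
\begin{equation}\label{fine}
|\gamma|\le c(\gamma)+C|\gamma|^{1+\beta},\qquad|\gamma'(t)-\gamma'(t')|\le C|t-t'|^{\beta/2}.
\end{equation}
Moreover, there is $\psi\in C_c^\infty(\R^n;\R^n)$ such that $\psi\cdot\tau\ge\frac12$ holds $|\mu|$-a.e.
\end{lema}

\begin{proof}
The first inequality follows from \eqref{chord} and Lemma \ref{morrey}. Applied to the restriction of $\gamma$ to an interval $J$, it gives
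$$
\frac1{|J|}\int_J|\gamma'-(\gamma')_J|^2=1-\frac{c(\gamma|_J)^2}{|J|^2}\le C|J|^\beta.
$$
The second inequality is then Campanato's criterion.

Let $\Sigma$ be the set of pairs $(\gamma(0),\gamma'(0))$, where $\gamma\colon[-1,1]\to\mathcal B$ is calibrated. Take $(y_1,v_1),(y_2,v_2)\in\Sigma$, given by arcs $\gamma_1,\gamma_2$, and suppose that $\delta=|y_1-y_2|\le t\le1$. Let $\sigma$ follow $\gamma_1$ on $[-t,0]$, then the segment from $y_1$ to $y_2$, and then $\gamma_2$ on $[0,t]$. By \eqref{chord}, Lemma \ref{morrey} and \eqref{fine},
$$
2t-\delta\le c(\sigma)+Ct^{1+\beta}\le t|v_1+v_2|+\delta+Ct^{1+\beta/2}.
$$
Fixing $t$ small, we find $\delta_0>0$ such that $v_1\cdot v_2\ge\frac12$ whenever $|y_1-y_2|\le\delta_0$.

Cover the projection of $\Sigma$ on $\mathcal B$ by finitely many balls $B_{\delta_0/2}(y_l)$, with $(y_l,v_l)\in\Sigma$. Let $\theta_l\in C_c^\infty(B_{\delta_0}(y_l))$ be cut-offs equal to $1$ on these balls, and set $\psi=\sum_l\theta_lv_l$. Then $\psi(y)\cdot v\ge\frac12$ for all $(y,v)\in\Sigma$. For $P_T$-almost every $\gamma$ and almost every $t\in[1,T-1]$, the pair $(\gamma(t),\tau(\gamma(t)))$ belongs to $\Sigma$. So \eqref{smirnov} gives $|\mu|(\{\psi\cdot\tau<\frac12\})\le2/T$, and we let $T\to\infty$.
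\end{proof}

\subsection{A closing argument. Proof of Theorem \ref{curves}}

The next proposition halves the excess of a loop while hardly increasing its length. This is where the strict inequality $p>2$ is needed.

\begin{prop}\label{closing}
There are $d_0,\kappa>0$ with the following property. If $0<d\le d_0$ and $\sigma$ is a loop with $|\sigma|\ge r_0$ and $\E(\sigma)\le d$, then there is a loop $\tilde\sigma$ in $\mathcal B$ with
$$
r_0\le|\tilde\sigma|\le(1+2d^\kappa)|\sigma|,\qquad\E(\tilde\sigma)\le d/2.
$$
\end{prop}

\begin{proof}
Fix $1<a<b<p/2$, and set
$$
\ell=|\sigma|,\qquad r=d^a,\qquad h=d^b,\qquad2\kappa=\min\Big\{\frac12-\frac bp,\ b-a,\ a\beta\Big\}.
$$
We take $d_0\le r_0$, so that $h\le r\le r_0\le\ell$. No constant below depends on $\ell$ or $d$.

We first show that $\mu$ is essentially carried by the $h$-neighborhood $S$ of $\sigma$. Let $\chi=(1-\operatorname{dist}(\cdot,\sigma)/h)_+$, and let $\psi$ be given by Lemma \ref{graph}. The field $\chi\psi$ vanishes outside $S$, and $|S|\le C\ell h^{n-1}$. By the first assertion of Lemma \ref{decay},
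$$
[\chi\psi]_s^p\le2\int_S|D^s(\chi\psi)|^p\le C\ell/h.
$$
Hence $[(1-\chi)\psi]_s\le C(\ell/h)^{1/p}$. The field $(1-\chi)\psi$ vanishes on $\sigma$. It is Lipschitz with compact support, so by mollification it may be used as a test field in Lemma \ref{stab}. We obtain
\begin{equation}\label{tube}
\tfrac12|\mu|(\R^n\setminus S)\le\int(1-\chi)\psi\cdot d\mu\le C\Big(\frac d\ell\Big)^{\frac12}\Big(\frac\ell h\Big)^{\frac1p}\le Cd^{2\kappa},
\end{equation}
where we used $\ell^{\frac1p-\frac12}\le r_0^{\frac1p-\frac12}$.

Let $T=(1+d^\kappa)\ell$. By \eqref{smirnov} and \eqref{tube} there is a calibrated arc $\gamma\colon[0,T]\to\mathcal B$ with
\begin{equation}\label{time}
|\{t\colon\gamma(t)\in S\}|\ge(1+d^\kappa)(1-Cd^{2\kappa})\,\ell.
\end{equation}
Splitting $\sigma$ into arcs of length at most $r$, we cover $S$ by $\lceil\ell/r\rceil$ sets of diameter at most $r+2h\le3r$. We claim that $\gamma$ visits one of these sets at two times that differ by at least $r_0$.

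Suppose not, and let $t<t'$ be two times at which $\gamma$ lies in the same set. Then $t'-t<r_0$, so $t'-t\le6r$ by \eqref{chordarc}. By \eqref{fine},
$$
t'-t\le r+2h+Cr^{1+\beta}\le r(1+Cd^{2\kappa}).
$$
The total time spent in $S$ is therefore at most $(\ell+r)(1+Cd^{2\kappa})\le(1+Cd^{2\kappa})\ell$. For $d_0$ small this contradicts \eqref{time}, and the claim is proved.

Thus $\gamma$ has a subarc of length in $[r_0,T]$ whose endpoints are at distance at most $3r$. Close it with a segment to get $\tilde\sigma$. For $d_0$ small we have $|\tilde\sigma|\le T+3r\le(1+2d^\kappa)\ell$, and $\E(\tilde\sigma)\le6d^a\le d/2$ by \eqref{close}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{curves}]
Extremal measures exist by Theorem \ref{exist}. Let $\mu$ be any of them, normalized as above.

Take a calibrated arc $\gamma\colon[0,T]\to\mathcal B$ with $T$ large. Two of the points $\gamma(jr_0)$ are at distance at most $d_0/2$. By \eqref{close} this gives a loop $\sigma_0$ in $\mathcal B$ with $|\sigma_0|\ge r_0$ and $\E(\sigma_0)\le d_0$. Iterating Proposition \ref{closing}, we get loops $\sigma_i$ in $\mathcal B$ with
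$$
\E(\sigma_i)\le2^{-i}d_0,\qquad r_0\le|\sigma_i|\le|\sigma_0|\prod_{j\ge0}\big(1+2(2^{-j}d_0)^\kappa\big)<\infty.
$$
Parametrize them on $[0,1]$ with constant speed. Along a subsequence, $|\sigma_i|\to\ell\ge r_0$ and $\sigma_i$ converges uniformly to a closed curve $\sigma$ with $|\sigma|\le\ell$. Moreover $\mu_{\sigma_i}\wto\mu_\sigma$. Lemma \ref{stab} gives $\mu_\sigma=\ell\mu$. Taking masses we find $|\sigma|=\ell$, and so $\E(\sigma)=0$.

Parametrize $\sigma$ by arc length and extend it periodically. All its subarcs are calibrated, so by \eqref{chordarc} it is injective on intervals of length $r_0$. It therefore has a shortest closed subarc $\Gamma$, which is a Jordan curve. Since $\Gamma$ is calibrated, $\E(\Gamma)=0$, and Lemma \ref{stab} yields
$$
\mu=\frac{\mu_\Gamma}{|\Gamma|}.
$$
All subarcs of the periodic extension of $\Gamma$ are calibrated. By \eqref{fine}, $\Gamma$ is a closed curve of class $C^{1,\beta/2}$.

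Finally, $\varphi$ is continuous by Lemma \ref{morrey}. Multiplying it by a compactly supported cut-off equal to $1$ near $\Gamma$, and mollifying, we see that $\langle\mu_\Gamma,\varphi\rangle$ is the usual line integral. Hence $\int_\Gamma\varphi=A|\Gamma|[\varphi]_s$.
\end{proof}

\subsection{The Riesz fractional gradient. Proof of Corollary \ref{riesz}}

Take $L(D)=\operatorname{curl}$. Then $\M$ consists of the finite measures $\nabla v$ with $v\in L^{n/(n-1)}(\R^n)$. The multiplier $G=-\operatorname{div}I_{1+\alpha}$ has degree $-\alpha$, so $\N(\mu)=\|G\mu\|_{n/(n-\alpha)}$ is admissible. Comparing symbols, we see that $G$ maps $\M$ bijectively onto the class of functions in the statement, with inverse $\nabla^\alpha$. In particular $\N$ is a strictly convex norm, and Theorem \ref{exist} provides an extremal.

Let $u$ be any extremal, and put $v=I_{1-\alpha}u$. Changing sign if necessary, we may choose $0<t<\operatorname{ess\,sup}v$. Let $v_1=(v-t)_+$ and $v_2=\min\{v,t\}$. By the coarea formula,
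$$
\N(\nabla v_1)+\N(\nabla v_2)\le A\,\mass(\nabla v_1)+A\,\mass(\nabla v_2)=A\,\mass(\nabla v)=\N(\nabla v_1+\nabla v_2).
$$
Strict convexity gives $v_1=\lambda v_2$ for some $\lambda>0$. This forces $v=(1+\lambda)t\,\chi_E$ with $E=\{v>t\}$, a set of finite measure and finite perimeter. Since $u=(-\Delta)^{\frac{1-\alpha}2}v$, the corollary follows.\qed

\begin{thebibliography}{99}

\bibitem{AT} Adimurthi and C. Tintarev. Defect of compactness in spaces of bounded variation. {\em J. Funct. Anal.}, 271:37--48, 2016.

\bibitem{BCL} K. Ball, E. A. Carlen, and E. H. Lieb. Sharp uniform convexity and smoothness inequalities for trace norms. {\em Invent. Math.}, 115:463--482, 1994.

\bibitem{BB} J. Bourgain and H. Brezis. New estimates for elliptic equations and Hodge type systems. {\em J. Eur. Math. Soc.}, 9:277--315, 2007.

\bibitem{BBM} J. Bourgain, H. Brezis, and P. Mironescu. $H^{1/2}$ maps with values into the circle: minimal connections, lifting, and the Ginzburg--Landau equation. {\em Publ. Math. Inst. Hautes \'Etudes Sci.}, 99:1--115, 2004.

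\bibitem{BL} H. Brezis and E. H. Lieb. A relation between pointwise convergence of functions and convergence of functionals. {\em Proc. Amer. Math. Soc.}, 88:486--490, 1983.

\bibitem{BVS} H. Brezis and J. Van Schaftingen. Circulation integrals and critical Sobolev spaces: problems of optimal constants. {\em Proc. Sympos. Pure Math.}, 79:33--47, 2008.

\bibitem{BCM} M. Briane, J. Casado-D\'iaz, and F. Murat. The div-curl lemma ``trente ans apr\`es'': an extension and an application to the $G$-convergence of unbounded monotone operators. {\em J. Math. Pures Appl.}, 91:476--494, 2009.

\bibitem{BG} T. Bullion-Gauthier. Existence of extremal functions in higher-order affine Sobolev inequalities. arXiv:2604.00640, 2026.

\bibitem{Chab} J. Chabrowski. Concentration-compactness principle at infinity and semilinear elliptic equations involving critical and subcritical Sobolev exponents. {\em Calc. Var. Partial Differential Equations}, 3:493--512, 1995.

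\bibitem{Contreras} G. Contreras. Ground states are generically a periodic orbit. {\em Invent. Math.}, 205:383--412, 2016.

\bibitem{FSS} J. Fern\'andez Bonder, N. Saintier, and A. Silva. The concentration-compactness principle for fractional order Sobolev spaces in unbounded domains and applications to the generalized fractional Brezis--Nirenberg problem. {\em NoDEA Nonlinear Differential Equations Appl.}, 25:Art. 52, 2018.

\bibitem{FL} R. L. Frank and M. Loss. Existence of optimizers in a Sobolev inequality for vector fields. {\em Ars Inveniendi Analytica}, 2022.

\bibitem{LS} L. Lanzani and E. M. Stein. A note on div curl inequalities. {\em Math. Res. Lett.}, 12:57--61, 2005.

\bibitem{Lions} P.-L. Lions. The concentration-compactness principle in the calculus of variations. The limit case, I and II. {\em Rev. Mat. Iberoamericana}, 1(1):145--201 and 1(2):45--121, 1985.

\bibitem{Mather} J. N. Mather. Action minimizing invariant measures for positive definite Lagrangian systems. {\em Math. Z.}, 207:169--207, 1991.

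\bibitem{MS} J. Mederski and A. Szulkin. A Sobolev-type inequality for the curl operator and ground states for the curl-curl equation with critical Sobolev exponent. {\em Arch. Ration. Mech. Anal.}, 241:1815--1842, 2021.

\bibitem{SSV} A. Schikorra, D. Spector, and J. Van Schaftingen. An $L^1$-type estimate for Riesz potentials. {\em Rev. Mat. Iberoam.}, 33:291--303, 2017.

\bibitem{Smirnov} S. K. Smirnov. Decomposition of solenoidal vector charges into elementary solenoids, and the structure of normal one-dimensional flows. {\em St. Petersburg Math. J.}, 5:841--867, 1994.

\bibitem{Strauss} M. J. Strauss. Variations of Korn's and Sobolev's inequalities. {\em Proc. Sympos. Pure Math.}, 23:207--214, 1973.

\bibitem{Triebel} H. Triebel. {\em Theory of function spaces}. Birkh\"auser, Basel, 1983.

\bibitem{VS} J. Van Schaftingen. Limiting Sobolev inequalities for vector fields and canceling linear differential operators. {\em J. Eur. Math. Soc.}, 15:877--921, 2013.

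\bibitem{VS2} J. Van Schaftingen. Limiting Bourgain--Brezis estimates for systems of linear differential equations: theme and variations. {\em J. Fixed Point Theory Appl.}, 15:273--297, 2014.

\bibitem{Widman} K.-O. Widman. H\"older continuity of solutions of elliptic systems. {\em Manuscripta Math.}, 5:299--308, 1971.

\end{thebibliography}

\end{document}
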